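# The theorems of Vignéras and Serre–Stark in characteristic ℓ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\ell\ge5$ be prime. We prove that a weakly holomorphic modular form of half-integral weight which is supported on finitely many square classes modulo a power of $\ell$ is congruent to a sum of unary theta series. There is no restriction on the weight or the level. We then prove that every Katz modular form of weight $1/2$ in characteristic $\ell$ is a sum of unary theta series and lifts to characteristic zero. The main tool is the expansion of the theta operator at the supersingular points of the Igusa curve.

## 1. Introduction

Throughout, $\ell\ge5$ is prime, $\theta=q\,d/dq$, and half-integral weight is meant in Shimura's sense. The operator $V_t$ replaces $q$ by $q^t$, and $U_t$ sends $\sum a(n)q^n$ to $\sum_{t\mid n}a(n)q^{n/t}$. For $t>0$ and an even periodic function $\varphi$ on $\mathbf Z$, put
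$$\Theta_{t,\varphi}=\sum_{n\in\mathbf Z}\varphi(n)q^{tn^2},\qquad \vartheta=\Theta_{1,1}.$$
A series is *supported on finitely many square classes* if all its exponents have the form $tx^2$, with $x\in\mathbf Q$ and $t$ in a fixed finite set.

Serre and Stark [SS] proved that the $\Theta_{t,\varphi}$ span the holomorphic modular forms of weight $1/2$. Vignéras [Vi] proved that a holomorphic form of half-integral weight supported on finitely many square classes is a combination of unary theta series of weight $1/2$ or $3/2$.

Modulo $\ell$ there are more examples, because $\theta$ and $V_\ell$ preserve modularity. The mod $\ell$ Vignéras problem asks whether these operators account for all of them. Such forms are the exceptional case in theorems on indivisibility of central $L$-values and on the distribution of coefficients in residue classes [OS, Br, BO1, AB].

**Previous results.** Bruinier [Br], Bruinier–Ono [BO1] and Ahlgren–Boylan [AB] found necessary conditions on the Hecke eigenvalues and weights of such forms. The classification results that I know of are the following.

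- Ahlgren, Choi and Rouse [ACR] solved the problem for cusp forms in Kohnen's plus space on $\Gamma_0(4)$, in weights less than $\ell(\ell+\frac32)$.
- Dicks [Di] solved it for cusp forms of level one with multiplier $\nu_\eta^r$, $(r,6)=1$, in weights less than $\ell^2/2$.
- Choi and Lee [CL] gave further sufficient conditions on $\Gamma_0(4)$.

We solve the problem for all weights and levels, allowing poles at the cusps and prime power moduli.

**Theorem A.** *Let $\mathfrak l$ be a prime above $\ell$ in a number field, and let $m\ge1$. Let $f$ be a weakly holomorphic form of any half-integral weight on $\Gamma_1(N)$, $4\mid N$, with $\mathfrak l$-integral coefficients in that field. The level may be divisible by $\ell$. If $f \bmod \mathfrak l^m$ is supported on finitely many square classes, then*
$$f\equiv\sum_t\Theta_{t,\varphi_t}\pmod{\mathfrak l^m},$$
*where $t$ runs over finitely many positive squarefree integers and the $\varphi_t$ are even, periodic and $\mathfrak l$-integral.*

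*If $\ell\nmid N$, then $f\bmod\mathfrak l$ is a linear combination of series $V_\ell^i\theta^jg$, where $g$ is the reduction of a unary theta series of weight $1/2$ or $3/2$ and level prime to $\ell$.*

Thus $f$ is supported on finitely many square classes modulo $\mathfrak l^m$ if and only if it is congruent to a holomorphic form of weight $1/2$.

For the second theorem let $4\mid N$ and $\ell\nmid N$. Following Ramsey [Ra], a *Katz form of weight $1/2$* on $\Gamma_1(N)$ over $\overline{\mathbf F}_\ell$ is a product $f=\vartheta h$, where $h$ is a regular function on $Y_1(N)_{\overline{\mathbf F}_\ell}$ and the weight one form $f^2$ is holomorphic at the cusps. No lift is assumed to exist. In weight one, Katz forms can fail to lift; for example, Buzzard [Bu] found one of level 82 modulo 199.

**Theorem B.** *Every Katz form of weight $1/2$ on $\Gamma_1(N)$ over $\overline{\mathbf F}_\ell$ is the reduction of a holomorphic form of weight $1/2$ on $\Gamma_1(N)$. In particular, it is a sum of unary theta series.*

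Semicontinuity gives this only for $\ell$ outside an unspecified finite set depending on $N$.

Here is an application of Theorem A. Let $f=\sum a(n)q^n$ be a cusp form of half-integral weight with real character and integer coefficients. By [BO1] and [AB, Theorem 1], either $f\bmod \ell$ is supported on finitely many square classes, or the $a(n)$ meet every residue class modulo $\ell^j$ infinitely often. Hence:

**Corollary.** *Unless such an $f$ is congruent modulo $\ell$ to a holomorphic form of weight $1/2$, its coefficients meet every residue class modulo every power of $\ell$ infinitely often.*

**Method.** Hecke theory away from $\ell$ cannot prove Theorem A. For example, $X=\sum_{j\ge0}\eta(8\ell^{2j}z)^3$ satisfies the same Hecke relations away from $\ell$ as a theta series. What excludes it is the equation $X-X^{\ell^2}=\eta(8z)^3$ modulo $\ell$, together with pole orders at supersingular points.

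This idea comes from Gee's work on companion forms [Ge, §4.3], which builds on Gross and Coleman–Voloch. Gee expands the theta operator at the supersingular points of an Igusa curve, bounds the poles of its iterates, and compares leading terms with those of Frobenius powers. We do this on the whole Igusa tower. Theorem B needs one further ingredient, which combines Borcherds products with semistable reduction. The primes $2$ and $3$ are not treated.

## 2. Standard facts

Let $\mathcal O$ be the ring of integers in the completed maximal unramified extension of a finite extension of $\mathbf Q_\ell$. Let $\varpi$ be a uniformizer and $\mathbf F=\overline{\mathbf F}_\ell$ the residue field.

Consider finite sums of weakly holomorphic forms of integral weights over $\mathcal O[1/\ell]$, on groups $\Gamma(N)\cap\Gamma_1(\ell^s)$ with $\ell\nmid N$. Let $D$ be the ring of those sums whose total $q$-expansion has coefficients in $\mathcal O$. The analogous module for half-integral weights is $\vartheta D=\eta D$. Write $R$ and $\mathcal M=\vartheta R$ for their reductions, viewed as spaces of $q$-series over $\mathbf F$.

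The space $\mathcal M$ is stable under $U_\ell$, under $V_t$ for positive $t\in\mathbf Z_{(\ell)}$, and under *twists*, that is, multiplication of the coefficients by a periodic function of the exponent.

For $u\in\widehat{\mathbf Z}^\times$ and $h$ of integral weight $k$, put $\langle u\rangle h=u_\ell^k\,h|\sigma_u$. Here $\sigma_u\in \mathrm{SL}_2(\mathbf Z)$ is congruent to $\mathrm{diag}(u^{-1},u)$ modulo the level. We use the following form of Katz's theory of divided congruences ([Ka1], [Ka2, Ch. V]; see also [Go]).

- The ring $R$ is the coordinate ring of the Igusa tower. That is, it is the union of the coordinate rings of the irreducible curves over $\mathbf F$ that classify ordinary elliptic curves with a full level $N$ structure of fixed determinant and an embedding of $\mu_{\ell^s}$.
- The operators $\langle u\rangle$ and the groups $\mathrm{SL}_2(\mathbf Z_p)$, $p\ne\ell$, preserve $D$. The group $\mathbf Z_\ell^\times$ acts on $R$ as the Galois group of the tower in the $s$-direction.

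Extend $\langle u\rangle$ to $\mathcal M$ by letting it fix $\vartheta$. Note that $\langle-1\rangle=1$. Let $u_0\in\widehat{\mathbf Z}^\times$ have component $1+\ell$ at $\ell$ and $1$ elsewhere, and put
$$\gamma=\langle u_0\rangle .$$
Every element of $\mathcal M$ is killed by a power of $\gamma-1$. The invariant ring $R^\gamma$ is the union of the coordinate rings of the ordinary noncuspidal loci of the Igusa curves $I_N$, which are the curves with $s=1$.

**The metaplectic action.** For $p\ne\ell$, the nonsplit double cover $G_p$ of $\mathrm{SL}_2(\mathbf Q_p)$ acts smoothly on the right on forms of half-integral weight [Gel]. The nontrivial element of its kernel acts by $-1$. The upper unipotent element $n(b)$ multiplies the coefficient of $q^n$ by $e_p(bn)$, where $e_p$ is an additive character with kernel $\mathbf Z_p$. For odd $p$, the canonical lift $K_p$ of $\mathrm{SL}_2(\mathbf Z_p)$ fixes all forms of level prime to $p$.

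Let $\delta\in G_p$ lift $\mathrm{diag}(p,p^{-1})$. The global matrix $\mathrm{diag}(p,p^{-1})$ acts in weight $k$ by $p^kV_{p^2}$ and is the product of its local components. Hence
$$f|\delta=\kappa_p\,V_{p^2}\langle p\rangle f\qquad(f\in\vartheta D).\tag{1}$$
Here $\kappa_p\in\mathcal O^\times$ is independent of $f$, and $\langle p\rangle$ corresponds to the idele with component $1$ at $p$ and $p$ elsewhere. Since $\eta$ is an eigenvector for the inverse image of $\mathrm{SL}_2(\mathbf Z_p)$, it follows that $G_p$ preserves $\vartheta D$ and acts on $\mathcal M$.

**Theta series.** Let $\mathcal T\subset\mathcal M$ be the span of the $\Theta_{t,\varphi}$ with $0<t\in\mathbf Z_{(\ell)}$ and $\varphi$ valued in $\mathbf F$. A constant $\Theta_{t,\varphi}$ is zero, by periodicity. So $\mathcal T$ is the direct sum of its subspaces attached to the individual square classes. Each of these subspaces is stable under twists. Each is also stable under $G_p$, by the classical transformation law for theta series.

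## 3. Primes different from ℓ

The first lemma is a version of an argument of Bruinier [Br].

**Lemma 1.** *Let $p\ne\ell$ be odd and $\nu\in\mathbf F_p^\times$. There is a constant $c=c(p,\nu)\in\mathbf F$ with the following property. If $f=\sum a(n)q^n\in\mathcal M$ is fixed by $K_p$ and has no exponent congruent to $\nu$ modulo $p$, then*
$$V_{p^2}\langle p\rangle f=c\sum_{p\mid n}a(n)q^n .$$
*If $\nu$ is a nonresidue, then $c=1$.*

*Proof.* The hypothesis says that
$$\sum_{j\bmod p}e_p(-j\nu/p)\,f|n(j/p)=0 .$$
The row lattices of the matrices $n(j/p)$ and $\delta$ are the $p+1$ sublattices of index $p$ in $\mathbf Z_p\oplus p^{-1}\mathbf Z_p$. The stabilizer of this lattice permutes them transitively. Its inverse image in $G_p$ therefore permutes the vectors $f|n(j/p)$ and $f|\delta$, up to signs independent of $f$.

Translating the relation by a suitable element gives $f|\delta=\sum_jc_j\,f|n(j/p)$, with the $c_j$ independent of $f$. The right side is the twist of $f$ by a function of $n\bmod p$. By (1), all exponents on the left are divisible by $p$. This proves the formula. If $\nu$ is a nonresidue, taking $f=\vartheta$ gives $c=1$. ∎

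For a compact open set $C\subset\mathbf Q_p^\times$, let $f_C$ be the part of $f$ with exponents in $C$. It is a twist of $f$.

**Lemma 2.** *Let $p\ne\ell$ and $f\in\mathcal M$. If $f_C\in\mathcal T$ for every coset $C$ of $(\mathbf Z_p^\times)^2$ in $\mathbf Q_p^\times$, then $f\in\mathcal T$.*

*Proof.* This is a Mautner-type argument. The function $e_p(bn)-1$ vanishes near $n=0$, and the exponents of $f$ are $p$-adically bounded. So $f|n(b)-f$ is a finite sum of twists of the $f_C$, and lies in $\mathcal T$.

The stabilizer $H\subset G_p$ of the class of $f$ in $\mathcal M/\mathcal T$ is thus open and contains every $n(b)$. Its image in $\mathrm{SL}_2(\mathbf Q_p)$ contains two distinct conjugates of the upper unipotent group, so it is all of $\mathrm{SL}_2(\mathbf Q_p)$. The cover does not split, so $H$ contains its kernel. Hence $2f\in\mathcal T$. ∎

## 4. Expansions at supersingular points

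The fraction field of $R[\vartheta]$ is algebraic over the function field of the $j$-line. Call a valuation of it *supersingular* or *cuspidal* according to the point of the $j$-line below it. Elements of $R[\vartheta]$ have no poles at other places.

Normalize each supersingular valuation $v$ to have value group $\mathbf Z$ on the curves $I_N$, and each cuspidal one so that the $j$-invariant has valuation $-1$. Put
$$w(f)=\max_{v\text{ supersingular}}(-v(f)),\qquad w_\infty(f)=\max_{v\text{ cuspidal}}(-v(f)),$$
with both equal to $-\infty$ for $f=0$.

**Lemma 3.** *Let $v$ be supersingular.*

*(a) The reduction of an integral form of weight $k\in\frac12\mathbf Z$ and level prime to $\ell$ has $w\le k$. Moreover $v(\Delta)=-12$, and $v(f)\in\frac12+\mathbf Z$ for every nonzero $f\in\mathcal M^\gamma$.*

*(b) For nonzero $f$ in $R^\gamma$ or $\mathcal M^\gamma$, we have $v(\theta f)\ge v(f)-\ell-1$, with equality if $\ell\nmid 2v(f)$.*

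*(c) For $f\in\mathcal M$, we have $w(V_\ell f)=\ell w(f)$ and $w_\infty(V_\ell f)=\ell w_\infty(f)$.*

*(d) If $f\in\mathcal M^\gamma$, $w_\infty(f)\le0$ and $w(f)<\frac12$, then $f=0$.*

*Proof.* The cover $I_N\to X(N)$ has degree $\ell-1$ and is totally ramified at the supersingular points. It carries a weight one form $a$ with $q$-expansion $1$, which has simple zeros at those points and no other zeros [Gr, §5]. The function whose $q$-expansion is that of a weight $k$ form $h$ is $h/a^k$. Apply this to squares of half-integral weight forms. Since $\Delta$ and $\vartheta^2$ have no noncuspidal zeros, we get $v(\Delta)=-12$ and $v(\vartheta)=-\frac12$. This proves (a).

The differential $dq/q$ is the Kodaira–Spencer image of $a^2$. It vanishes to order $2+(\ell-2)=\ell$ at a supersingular point of $I_N$. In a local parameter $x$ there,
$$\theta=(\text{unit})\cdot x^{-\ell}\frac{d}{dx}.$$
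This is the local form of the operator used in [Ge, §4.3]. It proves (b) on $R^\gamma$. For $f\in\mathcal M^\gamma$, apply it to $f^2$.

The tower and the cusp $\infty$ have a model over $\mathbf F_\ell$. So Frobenius on coefficients preserves $R[\vartheta]$ and permutes the valuations of each type. Since $V_\ell f$ is the $\ell$-th power of a Frobenius conjugate of $f$, we get (c).

In (d), part (a) shows that $f$ vanishes at every supersingular place. It has no poles, so it is zero. ∎

We regard periodic functions on $\mathbf Z$ as locally constant functions on $\widehat{\mathbf Z}$.

**Lemma 4.** *Let $\varphi$ be even, periodic and zero on $\ell\mathbf Z$, with $\varphi(u_0n)=\varphi(n)$. Then $g=\frac12\Theta_{1,\varphi}$ can be written as*
$$g=g'+T-V_{\ell^2}T',\qquad w(g')\le\tfrac12(\ell^2-2\ell),$$
*where $T,T'$ are reductions of weight $1/2$ theta series of level prime to $\ell$. Moreover $w(g)\le\ell^2/2$ and $w_\infty(g)\le0$.*

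*Proof.* Write $\varphi(n)=\sum_{r=1}^{\ell-1}n^r\psi_r(n)$, where $\psi_r$ has period prime to $\ell$ and parity $(-1)^r$. The $r$-th term of $g$ is $\theta^{\lfloor r/2\rfloor}$ applied to a theta series of weight $1/2$ or $3/2$ and level prime to $\ell$. It has no cuspidal poles.

For $r\le\ell-2$, Lemma 3 bounds its value of $w$ by
$$\tfrac32+\tfrac12(\ell-3)(\ell+1)=\tfrac12(\ell^2-2\ell).$$
Let $g'$ be the sum of these terms. The remaining term is $T-V_{\ell^2}T'$, where $T=\frac12\Theta_{1,\psi_{\ell-1}}$ and $T'=\frac12\Theta_{1,\psi_{\ell-1}(\ell\,\cdot)}$. The bound on $w(g)$ follows from Lemma 3(a) and (c). ∎

To go higher in the tower we need two computations modulo $\ell^2$. Put
$$L(n)=\frac{n^{2(\ell-1)}-n^{\ell-1}}{\ell}\bmod\ell,\qquad y=\frac{E_{\ell-1}-1}{\ell}\bmod\varpi\ \in R.$$
The function $L$ is even, periodic and zero on $\ell\mathbf Z$. For $\ell\nmid n$ it is the Fermat quotient, so $L(u_0n)=L(n)-1$.

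**Lemma 5.**

*(a) We have $\gamma y=y-1$, and $v(y)=-\ell+1/\ell$ for every supersingular $v$.*

*(b) If $\chi$ is even with period prime to $\ell$, then $w(\Theta_{1,L\chi})\le\ell^3+\frac12$.*

*Proof.* (a) The first claim follows from $\gamma E_{\ell-1}=(1+\ell)^{\ell-1}E_{\ell-1}$. By von Staudt's theorem, $y$ is a nonzero $\mathbf F_\ell$-multiple of $\sum\sigma_{\ell-2}(n)q^n$. This gives Serre's Artin–Schreier equation [Se]:
$$y-y^\ell=c\,\theta^{\ell-2}E_2,\qquad c\ne0 .$$
Since $E_2=\theta\Delta/\Delta$, Lemma 3(b) gives successively $v(\theta^iE_2)=-(i+1)(\ell+1)$ for $0\le i\le\ell-2$. Hence $\ell\,v(y)=-(\ell^2-1)$.

(b) Lift $\chi$ to an even $\mathcal O$-valued function with the same period, and let $T$ be its theta series. Then $\Theta_{1,L\chi}$ is the reduction of
$$G=\ell^{-1}\bigl(\theta^{\ell-1}T-\theta^{(\ell-1)/2}T\bigr).$$
The Serre derivative and the identity $12\,\theta E_2=E_2^2-E_4$ give
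$$\theta^iT=\sum_{s=0}^iF_{i,s}E_2^s,$$
where $F_{i,s}$ is an integral form of weight $\frac12+2i-2s$ and level prime to $\ell$. Kummer's congruences, applied to $E_2(z)-\ell E_2(\ell z)$, give
$$E_2\equiv(1-\ell)E_{2+\ell(\ell-1)}+\ell E_{\ell+1}^{\ell}\pmod{\ell^2}.$$
Both weights on the right are at most $\ell(\ell+1)$ and are congruent to $2$ modulo $\ell-1$.

Therefore $\ell G\equiv\sum_iH_i\pmod{\ell^2}$, for integral forms $H_i$ of level prime to $\ell$ and of weights $k-m_i(\ell-1)$. Here the $m_i$ are nonnegative integers and $k=\ell^3-\ell+\frac12$. The form $H=\sum H_iE_{\ell-1}^{m_i}$ has weight $k$ and is divisible by $\ell$. Expanding $E_{\ell-1}^{m_i}$ modulo $\ell^2$ gives
$$G\equiv H/\ell-y\sum m_iH_i\pmod\varpi .$$
By (a) and Lemma 3(a), the right side has $w\le k+\ell$. ∎

## 5. Proof of Theorem A

Let $S$ be a finite set of primes with $2\in S$ and $\ell\notin S$. Let $\mathcal M_S\subset\mathcal M$ consist of the reductions of sums of forms whose levels involve only primes in $S\cup\{\ell\}$. It is fixed by $K_p$ for $p\notin S\cup\{\ell\}$. It is stable under all $\langle u\rangle$, and under the twists and the $U$ and $V$ operators involving only primes in $S\cup\{\ell\}$.

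Let $\mathcal X$ be the space of series $X=\sum_{n\ge1}\varphi(n)q^{n^2}$ in $\mathcal M_S$ such that $\varphi(n)=0$ whenever $n$ has a prime factor in $S$. No periodicity of $\varphi$ is assumed.

**Proposition 6.** $\mathcal X\subset\mathcal T$.

*Proof.* **Step 1: a recursion.** Let $X\in\mathcal X$. Choose $M$, with set of prime factors $S\cup\{\ell\}$, such that $\langle u\rangle X$ depends only on $u\bmod M$. For primes $p\nmid M$, Lemma 1 gives $\langle p\rangle X=U_{p^2}X$, and this series is again in $\mathcal X$. By iteration,
$$\langle n\rangle X=U_{n^2}X\qquad(n\ge1,\ (n,M)=1).\tag{2}$$

So for each $j\ge0$, the value $\varphi(\ell^jn)$ with $(n,M)=1$ depends only on $\pm n\bmod M$. Extend it by zero to an even periodic function $\varphi_j(n)$. Put $g_j=\frac12\Theta_{1,\varphi_j}\in\mathcal T$ and $X_j=U_{\ell^{2j}}X\in\mathcal X$. Then
$$X_j=g_j+V_{\ell^2}X_{j+1}.\tag{3}$$
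It therefore suffices to show that some $X_j$ lies in $\mathcal T$.

By (2), $\gamma$ preserves $\mathcal X$ and replaces each $\varphi_j(n)$ by $\varphi_j(u_0n)$. In particular $\gamma X_j=(\gamma X)_j$.

By (3) and Lemma 3(c), we have $w(X_{j+1})\le\ell^{-2}\max(w(X_j),w(g_j))$. Thus, for any $B>0$,
$$w(g_j)\le B\text{ for all large }j\quad\Longrightarrow\quad w(X_j)\le B/\ell^2\text{ for all large }j.\tag{4}$$

**Step 2: the case $\gamma X=X$.** Here Lemma 4 applies to every $g_j$.

If $w_\infty(X_j)>0$, then (3) gives $w_\infty(X_{j+i})=\ell^{-2i}w_\infty(X_j)$ for all $i$. But the curves $I_N$ are tamely ramified over the cusp of the $j$-line, so $w_\infty$ takes values in $\mathbf Z_{(\ell)}$ on nonzero elements of $\mathcal M^\gamma$. Hence $w_\infty(X_j)\le0$ for all $j$.

By (4) with $B=\ell^2/2$, we can choose $j$ with $w(X_j)\le\frac12$. Write $g_j=g'+T-V_{\ell^2}T'$ as in Lemma 4. Then
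$$V_{\ell^2}(X_{j+1}-T')=X_j-T-g'.$$
The right side has $w<\ell^2/2$, so $w(X_{j+1}-T')<\frac12$. Lemma 3(d) gives $X_{j+1}=T'\in\mathcal T$.

**Step 3: the general case.** By induction on the power of $\gamma-1$ that kills $X$, we may assume that $(\gamma-1)X\in\mathcal T$. Its coefficient at $q^{n^2}$, for $n\ge1$, is then given by an even periodic function $\chi(n)$.

For all large $j$, the function $\chi_j(n)=\chi(\ell^jn)$ has period prime to $\ell$. It vanishes on even integers. Hence
$$T_j:=(\gamma-1)X_j=\tfrac12\Theta_{1,\chi_j}$$
is the reduction of a holomorphic form of weight $1/2$ and level prime to $\ell$.

For $\ell\nmid n$ we have $\varphi_j(u_0n)-\varphi_j(n)=\chi_j(n)$. So $\varphi_j+L\chi_j$ is invariant under $u_0$. Lemmas 4 and 5(b) give $w(g_j)\le\ell^3+\frac12$ for large $j$. By (4),
$$w(X_j)\le\ell+\frac1{2\ell^2}\qquad\text{for all large }j.\tag{5}$$

Fix such a $j$, and suppose that $T_j\ne0$. By Lemma 3(a) and (d), some supersingular $v$ has $v(T_j)=-\frac12$. Lemma 5(a) gives
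$$v(yT_j)=-\ell-\tfrac12+\tfrac1\ell\notin\tfrac12+\mathbf Z .$$
On the other hand, $X_j+yT_j$ is fixed by $\gamma$. So it is zero or has valuation in $\frac12+\mathbf Z$. Its leading term cannot cancel that of $yT_j$, and therefore
$$w(X_j)\ge\ell+\tfrac12-\tfrac1\ell .$$
This contradicts (5). Hence $T_j=0$, and Step 2 applies to $X_j$. ∎

**Theorem 7.** *Every $f\in\mathcal M$ supported on finitely many square classes lies in $\mathcal T$.*

*Proof.* Represent the classes by distinct squarefree integers. Choose $S$ so large that the following hold:

- $f\in\mathcal M_S$;
- the prime factors of these integers lie in $S\cup\{\ell\}$;
- their images in $\prod_{p\in S}\mathbf Q_p^\times/(\mathbf Q_p^\times)^2$ are distinct.

Apply Lemma 2 at each prime of $S$ in turn. This reduces us to the case where, for every $p\in S$, the exponents of $f$ lie in a single coset of $(\mathbf Z_p^\times)^2$. They then have the form $tn^2$, for a single nonzero $t\in\mathbf Z_{(\ell)}$ composed of primes in $S\cup\{\ell\}$, and integers $n\ge1$ with no prime factor in $S$.

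If $t<0$, then $f$ has finitely many terms, and Lemma 1 with $p$ large gives $f=0$. If $t>0$, then $f=V_tX$ with $X\in\mathcal X$, and Proposition 6 applies. ∎

**Proof of Theorem A.** Take $\mathcal O$ unramified over the completion at $\mathfrak l$. We prove by induction on $m$ that any $f\in\vartheta D$ supported on finitely many square classes modulo $\varpi^m$ is congruent to an integral sum of theta series.

By Theorem 7, $f=T+\varpi f'$, where $T$ is such a sum and $f'\in\vartheta D$. Then $f'$ is supported on finitely many square classes modulo $\varpi^{m-1}$, which completes the induction.

Now let $f=\sum a(n)q^n$ be as in Theorem A, and group the theta series by square class. The exponents of $f$ are integers, so we may take the $t$ to be squarefree integers. Since $2\varphi_t(n)\equiv a(tn^2)$ for $n\ne0$, the values of $\varphi_t$ may be taken in the given number field.

Finally let $\ell\nmid N$, so that $f\bmod\mathfrak l$ is fixed by $\gamma$. Choose a prime $p\equiv u_0$ modulo a sufficiently divisible integer. Then every $t$ is a square modulo $p$, and Lemma 1 gives $\varphi_t(u_0n)\equiv\varphi_t(n)\pmod{\mathfrak l}$. Hence $\varphi_t\bmod\mathfrak l$ is a finite combination of functions
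$$n\mapsto \mathbf 1_{\ell^i\mid n}\,(n/\ell^i)^r\,\psi(n/\ell^i),\qquad 0\le r\le\ell-1,$$
where $\psi$ has parity $(-1)^r$ and period prime to $\ell$. The corresponding series have the asserted form. ∎

## 6. Proof of Theorem B

We first show that a Katz form of weight $1/2$ has few square classes, using twisted Borcherds products in the spirit of [BO2]. Reductions of their logarithmic derivatives have also been used to study Ramanujan-type congruences [Ro, Wa].

**Proposition 8.** *Let $M=M_0r$, where $4\mid M_0$, $r\nmid M_0$ is prime, and $\ell\nmid M$. Put $\mathfrak o=\mathbf Z[\zeta_{8M}]$. Let $g=\sum a_g(n)q^n$ be a weakly holomorphic form of weight $1/2$ on $\Gamma_1(M)$. Assume:*

1. *$\langle u\rangle g=\left(\frac ur\right)g$ for all units $u\equiv1\pmod{M_0}$.*
2. *At every cusp, the coefficients of $g$ lie in $\mathfrak o\otimes\mathbf Z_{(\ell)}$, and those with negative exponent are divisible by $\ell$.*

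*Then $n\,a_g(n^2)\equiv0\pmod\ell$ for all $n\ge1$.*

*Proof.* **Step 1: a vector-valued form.** Put $\zeta=e^{2\pi i/M}$ and $g_d=\langle d\rangle g$. Consider the even lattice of binary quadratic forms
$$\Lambda=\{(A,B,C)\in\mathbf Z^3:M\mid A,\ 2\mid B\},\qquad Q=B^2/4-AC .$$
It has signature $(2,1)$. The elements of $\Lambda'/\Lambda$ are $(A,B,b/M)$, with $A,b$ modulo $M$ and $B$ modulo $2$.

Its Weil representation is $\rho_1\otimes\rho_2$, with bases $\mathbf e_B$ and $\mathbf e_{A,b}$. The group $\Gamma_0(4)$ acts on $\mathbf e_0$ through the multiplier of $\vartheta$. The two standard generators of $\mathrm{SL}_2(\mathbf Z)$ act in $\rho_2$ by
$$\mathbf e_{A,b}\mapsto\zeta^{-Ab}\mathbf e_{A,b},\qquad \mathbf e_{A,b}\mapsto M^{-1}\sum_{A',b'}\zeta^{Ab'+A'b}\mathbf e_{A',b'} .$$
Hence the vectors $\mathbf v_{(A,d)}=\sum_b\zeta^{bd}\mathbf e_{A,b}$ satisfy $\rho_2(\alpha)^{-1}\mathbf v_x=\mathbf v_{x\alpha}$.

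For primitive $x\in(\mathbf Z/M)^2$, choose $\alpha\in \mathrm{Mp}_2(\mathbf Z)$ with bottom row congruent to $x$, and put $G_x=(g|\alpha)\,\rho_1(\alpha)^{-1}\mathbf e_0$. This does not depend on the choice of $\alpha$. Then
$$F=\sum_xG_x\otimes\mathbf v_x$$
is weakly holomorphic of weight $1/2$ for $\rho_1\otimes\rho_2$. Since $G_{(0,d)}=g_d\mathbf e_0$, its components satisfy
$$F_{(0,0,b/M)}=\sum_{d\in(\mathbf Z/M)^\times}\zeta^{bd}g_d,\qquad F_{(0,1,b/M)}=0.\tag{6}$$
For units $u\equiv1\pmod{M_0}$, hypothesis 1 gives $G_{ux}=\left(\frac ur\right)G_x$. Therefore
$$F_{(u^{-1}A,\,B,\,uC)}=\left(\tfrac ur\right)F_{(A,B,C)}.\tag{7}$$

After multiplying $g$ by an integer prime to $\ell$, we may assume that $F$ has coefficients in $\mathfrak o$. Write $F=\sum\beta_iF_i$, where $(\beta_i)$ is a $\mathbf Z$-basis of $\mathfrak o$ and the $F_i$ have integer coefficients. Spaces of forms for the Weil representation have bases with rational coefficients [Mc], so each $F_i$ is modular. Each $F_i$ satisfies (7) and the second equation in (6), and has principal part divisible by $\ell$.

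**Step 2: the Borcherds product.** Fix $i$, and let $c_b(n)$ be the coefficients of the $(0,0,b/M)$-component of $F_i$. Put $\Gamma=\Gamma_1(M_0)\cap\Gamma_0(r)$.

An element of $\Gamma$ with lower right entry $d$ acts on $\Lambda'/\Lambda$ by $(A,B,C)\mapsto(d^{-2}A,B,d^2C)$. By (7) it fixes $F_i$. Also by (7), the zero component of $F_i$ vanishes.

Borcherds's theorem [Bo1, Theorem 13.3], applied with the isotropic vector $(0,0,1)$, gives a meromorphic function $\Psi$ on the upper half-plane with these properties.

- It has weight $0$ for $\Gamma$, with a character of finite order $e$ (finiteness is proved in [Bo2]). The function $\Psi^e$ is meromorphic at the cusps.
- Its zeros and poles are CM points. Their orders are sums of coefficients of the principal part of $F_i$, so they are divisible by $\ell$.
- Near $\infty$ it has the expansion
$$\Psi=q^{\rho}\prod_{n\ge1}\ \prod_{b\bmod M}(1-\zeta^bq^{2n})^{c_b(n^2)},\qquad\rho\in\mathbf Q.$$

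**Step 3: inertia at $r$.** Give the modular curve $X_\Gamma$ the model over $\mathbf Q$ on which Galois acts on functions through their $q$-expansions. Its cusps are defined over $\mathbf Q(\zeta_{M_0})$. Its Jacobian $J$ has semistable reduction at $r$ [DR]. So every element $\sigma$ of an inertia group at $r$ satisfies $(\sigma-1)^2=0$ on $J[\ell^\infty]$ [SGA7, Exp. IX].

Choose such a $\sigma$ with $\sigma\zeta=\zeta^u$, where $u\equiv1\pmod{M_0}$ and $\left(\frac ur\right)=-1$. By (7),
$$\Psi^e\cdot\sigma(\Psi^e)=q^{2e\rho}.$$
The left side is a modular function, so $\rho=0$ and $\sigma(\Psi^e)=\Psi^{-e}$. Since $\sigma$ fixes every cusp, $\Psi^e$ has order zero at every cusp. The group $\Gamma$ acts freely on the upper half-plane, so
$$\operatorname{div}\Psi^e=e\ell Z$$
for an integral divisor $Z$ with $\sigma Z=-Z$.

The class $[Z]\in J$ is torsion. Choose $m\ge1$ prime to $\ell$ such that $m[Z]$ has $\ell$-power order. Then $0=(\sigma-1)^2m[Z]=4m[Z]$, so $m[Z]=0$. Therefore
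$$\Psi^m=\Xi^\ell$$
for a modular function $\Xi=1+O(q)$ defined over a number field.

The poles of $\Xi$ are CM points, whose $j$-invariants are algebraic integers. So $P(j)\Xi$ is weakly holomorphic for some monic $P\in\mathbf Z[x]$, and $\Xi$ has bounded denominators. Since $\Xi^\ell$ has integral coefficients, Gauss's lemma shows that $\Xi$ does too. Hence
$$\theta\Psi/\Psi=(\ell/m)\,\theta\Xi/\Xi\equiv0\pmod\ell .$$

**Step 4: the coefficients.** We have
$$\theta\Psi/\Psi=-2\sum_{n,k\ge1}n\sum_b\zeta^{bk}c_b(n^2)\,q^{2nk}.$$
Multiply by $\beta_i$ and sum over $i$. Using (6) and $g_{-k}=g_k$, we obtain
$$2M\sum_{nk=s,\ (k,M)=1}n\,a_{g_k}(n^2)\equiv0\pmod\ell\qquad(s\ge1).$$
Every $g_d$ satisfies the hypotheses of the proposition, so the same congruences hold with $g_d$ in place of $g$. Induction on $s$ gives $s\,a_{g_d}(s^2)\equiv0$ for all $d$. ∎

**Proof of Theorem B.** The space of Katz forms is defined over $\mathbf F_\ell$, using the $\mu_N$-model of $Y_1(N)$. So let $f=\vartheta h=\sum a(n)q^n$ be defined over $\mathbf F_\ell$.

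*Finitely many square classes.* Since $Y_1(N)$ is affine, $h$ lifts to a regular function $\tilde h$ over $\mathbf Z_{(\ell)}$. The weakly holomorphic form $\tilde f=\vartheta\tilde h$ is $\ell$-integral at every cusp. Its principal parts are divisible by $\ell$, because $f$ is holomorphic at the cusps.

Let $t\ge1$ be squarefree and prime to $\ell$, with a prime factor $r\nmid N$. The form $g=\tilde f(tz)$ satisfies the hypotheses of Proposition 8 with $M=Nt$. Indeed, $\vartheta(tz)$ has character $\left(\frac t\cdot\right)$, and this agrees with $\left(\frac\cdot r\right)$ on units $u\equiv1\pmod{Nt/r}$. It follows that $a(tn^2)=0$ for $\ell\nmid n$.

Theorem 7 now applies to $\theta^{\ell-1}f=\sum_{\ell\nmid n}a(n)q^n$ and gives
$$\theta^{\ell-1}f=\sum_{t\mid N,\ t\text{ squarefree}}\Theta_{t,\varphi_t}.$$

*The exponents divisible by $\ell$.* The series $\theta^{\ell-1}f$ is the reduction of a form of level $N$ and weight $\frac12+(\ell^2-1)$. So it is fixed by $\langle p\rangle$ for every prime $p\equiv1\pmod{8N}$ with $p\ne\ell$. Each $t$ is a square modulo such a $p$, and Lemma 1 gives $\varphi_t(pn)=\varphi_t(n)$.

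By Dirichlet's theorem, $\varphi_t$ is invariant under $\mathbf Z_\ell^\times$. Thus it agrees away from $\ell\mathbf Z$ with an even function $\psi_t$ of period prime to $\ell$. Put
$$f'=f-\sum_t\Theta_{t,\psi_t}.$$
Then $\theta f'=0$, $w(f')\le\frac12$ and $w_\infty(f')\le0$. If $f'\neq0$, Lemma 3(d) gives a supersingular $v$ with $v(f')=-\frac12$. Lemma 3(b) then gives $\theta f'\ne0$, a contradiction. Hence
$$f=\sum_t\Theta_{t,\psi_t}.$$

*The level.* Let $p\nmid N\ell$ be prime. The decomposition of $\mathcal T$ by square classes is $G_p$-stable, so each $\Theta_{t,\psi_t}$ is fixed by $K_p$. If it is nonzero, Lemma 1 gives
$$\langle p\rangle^s\,\Theta_{t,\psi_t}=c^s\,U_{p^{2s}}\Theta_{t,\psi_t}\qquad(s\ge1)$$
with $c\in\mathbf F^\times$. For all sufficiently divisible $s$, this says that $\psi_t(n)=\psi_t(p^sn)$. So the least period of $\psi_t$ is prime to $p$.

Lifting the functions $\psi_t$, we obtain a holomorphic lift of $f$ of weight $1/2$ on $\Gamma_1(N')$, where $N\mid N'$ and $N'$ has the same prime factors as $N$. The index $[\Gamma_1(N):\Gamma_1(N')]=(N'/N)^2$ is prime to $\ell$. Averaging over the cosets gives an integral holomorphic form on $\Gamma_1(N)$ that reduces to $f$. ∎

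## References

[AB] S. Ahlgren, M. Boylan, *Coefficients of half-integral weight modular forms modulo $\ell^j$*, Math. Ann. 331 (2005).

[ACR] S. Ahlgren, D. Choi, J. Rouse, *Congruences for level four cusp forms*, Math. Res. Lett. 16 (2009), 683–701.

[Bo1] R. Borcherds, *Automorphic forms with singularities on Grassmannians*, Invent. Math. 132 (1998).

[Bo2] R. Borcherds, *Correction to "The Gross–Kohnen–Zagier theorem in higher dimensions"*, Duke Math. J. 105 (2000).

[Br] J. H. Bruinier, *Nonvanishing modulo $\ell$ of Fourier coefficients of half-integral weight modular forms*, Duke Math. J. 98 (1999).

[BO1] J. H. Bruinier, K. Ono, *Coefficients of half-integral weight modular forms*, J. Number Theory 99 (2003), 164–179.

[BO2] J. H. Bruinier, K. Ono, *Heegner divisors, $L$-functions and harmonic weak Maass forms*, Ann. of Math. 172 (2010).

[Bu] K. Buzzard, *Computing weight one modular forms over $\mathbf C$ and $\overline{\mathbf F}_p$*, arXiv:1205.5077.

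[CL] D. Choi, Y. Lee, *Modular forms of half-integral weight on $\Gamma_0(4)$ with few nonvanishing coefficients modulo $\ell$*, Open Math. 20 (2022).

[DR] P. Deligne, M. Rapoport, *Les schémas de modules de courbes elliptiques*, Lecture Notes in Math. 349 (1973).

[Di] R. Dicks, *Congruences for level 1 cusp forms of half-integral weight*, arXiv:2012.10587.

[Ge] T. Gee, *Companion forms over totally real fields*, arXiv preprint (2004).

[Gel] S. Gelbart, *Weil's representation and the spectrum of the metaplectic group*, Lecture Notes in Math. 530 (1976).

[Go] F. Gouvêa, *Arithmetic of $p$-adic modular forms*, Lecture Notes in Math. 1304 (1988).

[Gr] B. Gross, *A tameness criterion for Galois representations associated to modular forms (mod $p$)*, Duke Math. J. 61 (1990).

[Ka1] N. Katz, *Higher congruences between modular forms*, Ann. of Math. 101 (1975).

[Ka2] N. Katz, *$p$-adic interpolation of real analytic Eisenstein series*, Ann. of Math. 104 (1976).

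[Mc] W. McGraw, *The rationality of vector valued modular forms associated with the Weil representation*, Math. Ann. 326 (2003).

[OS] K. Ono, C. Skinner, *Fourier coefficients of half-integral weight modular forms modulo $\ell$*, Ann. of Math. 147 (1998), 453–470.

[Ra] N. Ramsey, *Geometric and $p$-adic modular forms of half-integral weight*, Ann. Inst. Fourier 56 (2006).

[Ro] L. Rolen, *Class polynomial obstructions to canonical congruences for the smallest parts function*, arXiv:2610.27145.

[Se] J.-P. Serre, *Formes modulaires et fonctions zêta $p$-adiques*, Lecture Notes in Math. 350 (1973).

[SGA7] A. Grothendieck, *Groupes de monodromie en géométrie algébrique I*, Lecture Notes in Math. 288 (1972).

[SS] J.-P. Serre, H. Stark, *Modular forms of weight $1/2$*, Lecture Notes in Math. 627 (1977).

[Vi] M.-F. Vignéras, *Facteurs gamma et équations fonctionnelles*, Lecture Notes in Math. 627 (1977).

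[Wa] W. Wang, *A classification of simple congruences for modular and mock modular forms of weights $1/2$ and $3/2$*, arXiv:2612.08983.
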